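\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pa}{\partial}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\title{Euler limit of the hard-point gas with unequal masses under vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the compressible Euler equations, in the smooth regime, from a one-dimensional gas of elastically colliding particles whose masses are periodic and not all equal. The particles receive small random kicks, but the total variance received by one particle over the whole macroscopic evolution may tend to zero. Such a noise is too weak to impose local equilibrium, and for equal masses the conclusion is false. The main step is a theorem on the noiseless infinite gas: every translation invariant stationary state with finite Fisher information in the velocities is a mixture of Gibbs states. We prove it with test functions that are constant along specularly reflected characteristics.
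\end{abstract}

\tableofcontents

\section{Introduction}

The derivation of the Euler equations from Newton's laws at a fixed density is an old problem, see Morrey \cite{Morrey} and Spohn \cite{Spohn}. Its central difficulty is to show that the mechanical interactions drive the system to local equilibrium. The known derivations for non-integrable systems avoid this by adding a noise that acts infinitely often on each particle during the macroscopic evolution. It has remained open whether the interactions themselves can be shown to do the work, when the noise felt by a particle stays bounded or tends to zero. We answer this question for the hard-point gas with unequal masses, a standard model of a non-integrable fluid \cite{Casati,MendlSpohn,Blast}.

Let $(m_j)_{j\in\Z}$ be a $p$-periodic sequence of positive masses, with
\[
\frac1p\sum_{j=1}^pm_j=1,\qquad \mu:=\frac1p\sum_{j=1}^pm_j^2 .
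\]
Unless stated otherwise, \emph{the masses are not all equal}. For $N\in p\mathbb N$ we place $N$ point particles on a circle of length $N$, at positions $q_j\le q_{j+1}$, with $q_{j+N}=q_j+N$. They move freely with velocities $v_j$ and collide elastically. We write
\[
r_j=q_{j+1}-q_j,\qquad w_j=\sqrt{m_j}\,v_j .
\]
Each particle carries an independent Poisson clock of rate one. When the clock of particle $j$ rings, its velocity receives the kick
\begin{equation}\label{kick}
w_j\longmapsto S(w_j)+\sqrt{2\gamma}\,Z,\qquad S(w)=\frac{w}{\sqrt{1+2\gamma w^2}},\qquad \gamma=\frac{\kappa_N}{N},
\end{equation}
where $Z$ is a fresh standard Gaussian variable. This is a step of length $\gamma$ of the Langevin equation $dw=-w^3ds+\sqrt2\,dB$. The friction is there to control the cubic energy current. It is not needed for local equilibrium.

We observe the gas on the Euler scale, at positions $x=q/N\in\T=\R/\Z$ and microscopic times $Nt$. Up to the macroscopic time $T$, the Gaussian kicks received by one particle have total variance $2\kappa_NT$. We are interested in $\kappa_N\to\kappa<\infty$, including $\kappa=0$. The expected limit for the density, velocity and temperature is
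\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\pa_tn+\pa_x(nu)=0,\\
&\pa_tu+u\pa_xu+n^{-1}\pa_x(n\theta)=\kappa F(u,\theta),\\
&\pa_t\theta+u\pa_x\theta+2\theta\pa_xu=\kappa G(u,\theta),
\end{aligned}\right.
\end{equation}
where $F(u,\theta)=-\mu u^3-3u\theta$ and $G(u,\theta)=2-6\theta(u^2+\theta)$. For $\kappa=0$ this is the Euler system of a one-dimensional monatomic gas.

\medskip
The reference result on the Euler limit is due to Olla, Varadhan and Yau \cite{OVY}, who used Yau's relative entropy method \cite{Yau}. They modify the kinetic energy and add a conservative noise whose intensity diverges on the Euler scale. Their local limit states are then invariant under the noise alone, and this is what identifies them. The ergodic theorems of Fritz, Funaki and Lebowitz \cite{FFL} and Liverani and Olla \cite{LO}, and the Euler limit of Braxmeier-Even and Olla \cite{BEO} for anharmonic chains, rest on the same mechanism. It is not available when $\kappa<\infty$.

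Without noise, hydrodynamic equations have been derived for integrable systems such as hard rods \cite{BDS} and disordered harmonic chains \cite{BHO}. Deng, Hani and Ma \cite{DHM} reach the Euler equations for hard spheres through the Boltzmann equation, at vanishing volume fraction. On the side of stationary states, Gurevich and Suhov \cite{GS} treated a class of pair potentials and measures generated by regular, decaying many-body functions of bounded order. To our knowledge, no Euler limit at fixed density was known for a non-integrable Hamiltonian system with bounded macroscopic noise.

\medskip
Our method comes from kinetic theory. Following \cite{CMT}, Cesbron \cite{Cesbron} studied a Fokker--Planck equation with specular reflection by means of the test functions $\psi(\eta(x,\varepsilon v))$, where $\eta(x,v)$ is the endpoint of the billiard path issued from $x$ with displacement $v$. These functions are constant along the characteristics and satisfy the boundary condition. They turn an operator in velocity into an operator in position. For a flat wall the Jacobian matrix of $\eta$ is an isometry.

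A block of hard points is a billiard with flat walls, and we use such functions to test its law. They show that a velocity derivative at time $t$ is, up to an isometry, the derivative $\nabla_w-t\nabla_y$ at time $0$, where $y$ is the position of the block. The Fisher information in velocity is therefore a quadratic polynomial in $t$. If it remains bounded, the law cannot depend on the positions.

For a single flat billiard this observation is close to the energy identity of Guillemin and Kazhdan \cite{GK}; see also Forni and Moll \cite{FM}. That a weak noise only detects invariants of Sobolev regularity is the principle behind the work of Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ}. We also use the entropy production bound of Guo, Papanicolaou and Varadhan \cite{GPV}, and the splitting of an infinite system into finite clusters, which goes back to Sinai \cite{Sinai}.

\subsection{Preliminaries on the hard-point gas}\label{prelim}

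\paragraph{Finite systems.}
Put $y_j=\sqrt{m_j}\,q_j$ and
\[
\alpha_j=\frac{e_{j+1}}{\sqrt{m_{j+1}}}-\frac{e_j}{\sqrt{m_j}},\qquad\text{so that}\quad r_j=\alpha_j\cdot y .
\]
The collision of $j$ and $j+1$ acts on $w$ by the orthogonal reflection $R_j$ in $\alpha_j^\perp$. Thus finitely many particles, on the line or on the circle, form a polyhedral billiard.

We call their motion on $[0,t]$ \emph{generic} if it has finitely many collision times, none at $0$ or $t$, and if at each of them exactly one gap vanishes, with non-zero relative velocity. Lebesgue almost every initial state has a generic motion, and the flow preserves the Lebesgue measure \cite[Chapter 6]{CFS}. In particular the kicked process is well defined for absolutely continuous initial laws.

Generic initial states form an open set, on which the sequence of collisions is locally constant. On the line, the state at time $t$ is
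\begin{equation}\label{eta}
\eta(y,tw)=R(y+tw),\qquad w(t)=Rw,
\end{equation}
where $R$ is the product of the reflections encountered. Indeed, each reflection fixes the point at which it occurs. By induction on the collisions, a generic motion is also stable under small changes of the initial state and under kicks of small total size. The positions stay uniformly close, and so do the velocities away from the collision times.

\paragraph{Entropy and Fisher information.}
We write $h(f)=-\int f\log f$, and $H(\cdot|\cdot)$ for the relative entropy. For a probability $P$ on a space with a coordinate $w_j$, set
\[
I_j(P)=\sup_\phi\ \E_P\big[2\pa_{w_j}\phi-\phi^2\big],
\]
where $\phi$ ranges over the $C^1_c$ functions of finitely many coordinates. If $I_j(P)<\infty$, the Riesz theorem gives a unique $\xi_j\in L^2(P)$ with $\E_P\xi_j^2=I_j(P)$ and
\begin{equation}\label{ibp}
\E_P[\pa_{w_j}\phi]=-\E_P[\xi_j\phi].
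\end{equation}
By disintegration, $\xi_j$ is the logarithmic derivative of the law of $w_j$ given all other coordinates. Hence \eqref{ibp} extends to every measurable $\phi\in L^2(P)$ that is $C^1$ in $w_j$ with bounded derivative.

We use two classical inequalities.
\begin{itemize}
\item Adding an independent $\mathcal N(0,2\gamma)$ variable to $w_j$ increases $h$ by at least $\gamma$ times the information $I_j$ of the resulting law. This follows from de Bruijn's identity, since $I_j$ decreases along the heat flow.
\item If $Q$ is a product measure and each coordinate belongs to at most $k$ of the sets $A$ of a family, then the marginals satisfy Shearer's inequality $\sum_AH(P_A|Q_A)\le kH(P|Q)$.
\end{itemize}

\paragraph{Gibbs states.}
A configuration of the infinite gas is $\omega=(r_j,w_j)_{j\in\Z}\in((0,\infty)\times\R)^\Z$, and $\sigma$ denotes the shift of the labels by $p$. For $\lambda,\Theta>0$ and $U\in\R$, the Gibbs state $\G_{\lambda,U,\Theta}$ is the product measure under which $r_j$ is exponential with mean $\lambda$ and $w_j$ has law $\mathcal N(\sqrt{m_j}\,U,\Theta)$.

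\subsection{Main results}

Solutions of the infinite system need a condition at infinity. In the next definition the set of labels is $\Z$ or a half-line, and $I$ is a compact time interval.

\begin{defi}
An ordered family of paths $q_j\in H^1(I)$ is \emph{tame} if there are $C,\varrho>0$ such that, in each infinite direction $\pm$,
\[
\limsup_{n\to\infty}\frac1n\sum_{0<\pm j\le n}\int_I\dot q_j^2\le C,
\]
and, for every $t\in I$,
\[
\liminf_{n\to\infty}\frac1n\#\{j:\ 0<\pm j\le n,\ r_j(t)\ge\varrho\}\ge\varrho .
\]
The family is a \emph{regular motion} if each particle moves freely except at finitely many times, at each of which it collides elastically with exactly one neighbour, of different velocity.
\end{defi}

\begin{defi}\label{defstat}
A \emph{stationary state} is a $\sigma$-invariant probability $\nu$ on configurations such that:
\begin{enumerate}
\item $\E_\nu[r_j+w_j^2]<\infty$, and the finite-dimensional marginals of $\nu$ are absolutely continuous;
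\item there is a random family $(q_j(t))_{j\in\Z,\,t\in\R}$, which is a tame regular motion on every compact interval, and whose configuration $\omega(t)$ has law $\nu$ for every $t\in\Q$.
\end{enumerate}
\end{defi}

Tameness is automatic for translation invariant solutions of finite mean energy, see Step 2 in Section \ref{secloc}. Our first result involves no noise.

\begin{thm}\label{thmstat}
Let $\nu$ be a stationary state with $I_j(\nu)<\infty$ for $1\le j\le p$. Then $\nu$ is a mixture of Gibbs states $\G_{\lambda,U,\Theta}$.
\end{thm}

No decay of correlations, no regularity in the positions and no symmetry of the velocities is assumed.

We now return to the kicked gas. Let $f_t$ be its density at the microscopic time $Nt$. Let $\pi_N$ be the law with uniform positions and independent standard Gaussian $w_j$. To look at the gas locally, choose $\tau$ uniform in $[0,T]$ and $J$ uniform in $\{p,2p,\dots,N\}$, independently of the rest, and set
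\[
X^N=\frac{q_J(N\tau)}N\in\T,\qquad \omega^N=\big(r_{J+j}(N\tau),w_{J+j}(N\tau)\big)_{j\in\Z}.
\]

\begin{thm}\label{thmloc}
Assume that $\kappa_N\to\kappa\in(0,\infty)$ and $H(f_0|\pi_N)\le C_0N$. The laws of $(\tau,X^N,\omega^N)$ are tight. For every limit $(\tau,X,\omega)$ there are random parameters $(\lambda,U,\Theta)$ such that, given $(\tau,X,\lambda,U,\Theta)$, the law of $\omega$ is $\G_{\lambda,U,\Theta}$.
\end{thm}

Here $T$ is arbitrary, so local equilibrium also holds after shocks have formed. To identify the parameters we need a smooth solution. Given positive $n,\theta$ with $\int_\T n=1$, and $u$, define the local Gibbs density
\begin{equation}\label{psi}
\psi_t(q,w)=\frac1{V_N}\prod_{j=1}^N\frac{n}{\sqrt{2\pi\theta}}\exp\Big(-\frac{(w_j-\sqrt{m_j}\,u)^2}{2\theta}\Big),\qquad V_N=\frac{N^N}{(N-1)!}.
\end{equation}
In the $j$-th factor the fields are evaluated at $(t,q_j/N)$. The number $V_N$ is the volume of the space of positions. Under $\psi_t$ the points $q_j/N$ are a cyclically ordered independent sample of density $n$.

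\begin{thm}\label{thmeuler}
Assume that $\kappa_N\to\kappa\in(0,\infty)$. Let $(n,u,\theta)$ be a $C^1$ solution of \eqref{euler} on $[0,T]\times\T$ with $n,\theta>0$ and $\int_\T n=1$, and let $f_0=\psi_0$. Then
\[
\sup_{t\le T}\frac1NH(f_t|\psi_t)\longrightarrow0 .
\]
For every $\varphi\in C(\T)$, with the particles taken at time $Nt$,
\begin{equation}\label{lln}
\frac1N\sum_{j=1}^N\varphi\Big(\frac{q_j}N\Big)\begin{pmatrix}m_j\\ m_jv_j\\ m_jv_j^2/2\end{pmatrix}
\longrightarrow\int_\T\varphi\begin{pmatrix}n\\ nu\\ n(u^2+\theta)/2\end{pmatrix}(t,x)\,dx
\end{equation}
in probability, uniformly in $t\in[0,T]$.
\end{thm}

Since $\kappa$ can be arbitrarily small, the noise can be made to vanish.

\begin{cor}\label{corzero}
Let $(n,u,\theta)$ be a $C^\infty$ solution on $[0,T]\times\T$ of the Euler equations, that is of \eqref{euler} with $\kappa=0$, with $n,\theta>0$ and $\int_\T n=1$. Let $f_0=\psi_0$. There is a sequence $\kappa_N^*\to0$ such that \eqref{lln} holds whenever $\kappa_N\to0$ and $\kappa_N\ge\kappa_N^*$.
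\end{cor}

\begin{rmq}\upshape
The corollary is false for equal masses. Collisions then only exchange labels, so the unlabelled particles are independent. When $\kappa_N\to0$, their empirical measure converges to $f=M_0(x-tv,v)$, where $M_0$ is the initial local Maxwellian. The heat flux $Q=\int(v-u)^3f\,dv$ of this solution satisfies $\pa_tQ=-3n\theta\,\pa_x\theta$ at $t=0$. The Euler equations would require $\pa_xQ=0$, which fails unless the initial temperature is constant. Thus local equilibrium in Corollary \ref{corzero} comes from the collisions.
\end{rmq}

We do not reach the noiseless gas $\kappa_N=0$, and the sequence $\kappa_N^*$ is not explicit. The natural way to remove the noise would be to prove Theorem \ref{thmstat} under a finite entropy assumption only, and we do not know how to do this.

Section \ref{secapriori} contains the a priori estimates. Theorem \ref{thmstat} is proved in Section \ref{secstat}, Theorem \ref{thmloc} in Section \ref{secloc}, and the Euler limit in Section \ref{seceuler}. The assumption on the masses enters only through Lemma \ref{lemgroup}, which is proved in the appendix.

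\section{A priori estimates}\label{secapriori}

Constants $C,c$ may depend on the masses, on $T$, $\kappa$ and $C_0$, and later on the solution of \eqref{euler}. They never depend on $N$.

Let $\mathcal E=\frac12\sum_{j=1}^Nw_j^2$, and let $K_j$ be the action of the kick \eqref{kick} on densities. Write $f_t^{\rm c}$ for the density at time $Nt$ given the ringing times of all the clocks, and put $\bar h(t)=\E\,h(f_t^{\rm c})$. By concavity, $\bar h(t)\le h(f_t)$.

\begin{prop}\label{propapriori}
Under the assumptions of Theorem \ref{thmloc}, for $0\le s\le t\le T$,
\begin{equation}\label{prod}
\bar h(t)-\bar h(s)\ge\kappa_N\int_s^t\sum_{j=1}^N\E\big[I_j(K_jf_{t'}^{\rm c})-3w_j(Nt')^2\big]dt' .
\end{equation}
Moreover,
\begin{equation}\label{bounds}
\E\,\mathcal E(Nt)+H(f_t|\pi_N)+\int_0^T\sum_{j=1}^N\E\,I_j(K_jf^{\rm c}_{t'})\,dt'\le CN .
\end{equation}
If $\E\,\mathcal E(0)^3\le CN^3$, then a bound of the same form holds up to time $NT$.
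\end{prop}

\begin{proof}
The entropy inequality gives $\E\,\mathcal E(0)\le CN$. The billiard flow preserves $\mathcal E$. Since $|S(w)|\le|w|$ and the odd moments of $Z$ vanish, one kick increases the conditional mean of $\mathcal E^k$ by at most $C_k\gamma(1+\mathcal E)^{k-1}$. Kicks occur at total rate $N^2$ in macroscopic time, and $N^2\gamma=\kappa_NN$. The bounds on the energy follow by induction on $k\le3$.

The entropy $h(f^{\rm c}_t)$ is constant between kicks. The map $S$ is injective and
\[
\log S'(w)=-\tfrac32\log(1+2\gamma w^2)\ge-3\gamma w^2 .
\]
With de Bruijn's inequality this gives
\[
h(K_jf)-h(f)\ge\gamma\Big(I_j(K_jf)-3\int w_j^2f\Big).
\]
We sum over the kicks and replace each clock by its compensator $N\,dt'$. This proves \eqref{prod}. Finally,
\[
0\le H(f|\pi_N)=-h(f)+\log V_N+\frac N2\log2\pi+\int\mathcal Ef .
\]
Hence $\bar h(t)\le\log V_N+CN$ and $\bar h(0)\ge\log V_N-CN$. Together with \eqref{prod} and $\kappa>0$, these bounds give \eqref{bounds}.
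\end{proof}

\section{Stationary states of the infinite gas}\label{secstat}

In this section we prove Theorem \ref{thmstat}. Let $\nu$ be as in its statement, and let $\xi_j$ be given by \eqref{ibp}. Then $\xi_{j+p}=\xi_j\circ\sigma$. We begin with a deterministic lemma.

\begin{lemma}\label{lemcuts}
Consider two tame families on $I$ with the same labels and the same gaps at a time $t_0$. There is $\delta>0$ such that, in each infinite direction, infinitely many gaps stay positive in both families during $I\cap[t_0-\delta,t_0+\delta]$.

Two tame regular motions coincide if they have the same positions and velocities at a time when all gaps are positive.
\end{lemma}

\begin{proof}
If $r_j(t_0)\ge\varrho$ and $r_j$ vanishes within time $\delta$ of $t_0$, then
\[
\varrho^2\le2\delta\int_I(\dot q_j^2+\dot q_{j+1}^2).
\]
In each family such labels have upper density at most $4C\delta/\varrho^2$. The labels with $r_j(t_0)\ge\varrho$ have lower density at least $\varrho$. The first assertion follows for small $\delta$.

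Suppose that two tame regular motions agree up to a time $t$. Near $t$ they split into the same finite isolated blocks. The regular motion of a finite block is determined by its positions and incoming velocities, so the two motions agree slightly beyond $t$. Continuity of the paths completes the argument forwards in time, and the backward direction is identical.
\end{proof}

\subsection{Auxiliary problem}

Fix a block $B=\{k+1,\dots,l-1\}$. We describe a configuration by $\omega=(e,z)$ as follows.
\begin{itemize}
\item The exterior datum $e$ consists of the gaps and velocities of the half-lines $\{j\le k\}$ and $\{j\ge l\}$, together with the distance $q_l-q_k$.
\item The interior datum is $z=(y,w)\in\R^B\times\R^B$, where now $y_j=\sqrt{m_j}\,(q_j-q_k)$.
\end{itemize}
Given $e$, the vector $y$ ranges over an open simplex $\Delta_e$. Let $\nu_e$ be the conditional law of $z$. We shall test $\nu_e$ against functions that are constant along the reflected characteristics \eqref{eta} of the block.

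\subsubsection{Construction of the flow}

Let $t>0$ be rational. Let $E_t$ be the set of $e$ from which the two half-lines, each evolving by itself, have tame regular motions on $[0,t]$, with $q_k<q_l$ throughout and no collision at time $t$. By Lemma \ref{lemcuts} these motions are unique, and the map sending $e$ to the final exterior datum $e'$ is injective. Tame regular motions form a Borel set of paths. By the Lusin--Souslin theorem, $E_t$, the motions and the map $e'\mapsto e$ are therefore Borel.

For $e\in E_t$, let $O_e^t$ be the set of $z$ for which the motion of the isolated block on $[0,t]$ is generic and stays strictly between $q_k$ and $q_l$. This set is open. Put $O^t=\{(e,z):e\in E_t,\ z\in O_e^t\}$. For $(e,z)\in O^t$, the three motions glue to a tame regular motion of the whole gas. By \eqref{eta} its final configuration is
\begin{equation}\label{Phi}
\Phi(e,y,w)=\big(e',\ R(y+tw)-d_e,\ Rw\big).
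\end{equation}
The orthogonal matrix $R$ is a locally constant function of $z$. The vector $d_e$ accounts for the displacement of particle $k$ and depends only on $e$.

We record three properties, for the random motion of Definition \ref{defstat}.
\begin{enumerate}
\item[(a)] Almost surely, $\omega(0)\in O^t$ if and only if $\omega(t)\in\Phi(O^t)$, and in that case $\omega(t)=\Phi(\omega(0))$. This is the uniqueness in Lemma \ref{lemcuts}, used forwards and backwards. In particular $\Phi$ maps $\nu|_{O^t}$ to $\nu|_{\Phi(O^t)}$.
\item[(b)] Almost surely, if $r_k$ and $r_{l-1}$ stay positive on $[0,t]$, then $\omega(0)\in O^t$. Indeed, the exterior paths show that $e\in E_t$. The motion of the block is generic because its law is absolutely continuous.
\item[(c)] For almost every $e$, we have $e\in E_t$ for all small rational $t$, and the sets $O_e^t$ cover the whole of $\Delta_e\times\R^B$. The first claim follows from (b). For the second, take $t$ so small that the given $z$ undergoes no collision.
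\end{enumerate}

\subsubsection{From velocity derivatives to position derivatives}

\begin{prop}\label{propscore}
There are measurable functions $\zeta_j$, with $\zeta_{j+p}=\zeta_j\circ\sigma$, that have the following properties for every block $B$.
\begin{enumerate}
\item For almost every $e$, we have $\nabla_y\nu_e=\zeta_B\,\nu_e$ in the sense of distributions on $\Delta_e\times\R^B$.
\item For rational $s$ and $t>0$, almost surely on the event that $r_k$ and $r_{l-1}$ stay positive on $[s,s+t]$,
\begin{equation}\label{cov}
\xi_B(\omega(s+t))=R\big(\xi_B(\omega(s))-t\,\zeta_B(\omega(s))\big).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $D$ be a ball of $\R^B\times\R^B$ with rational centre and radius. Let $A$ be a Borel subset of $\{e\in E_t:\overline D\subset O_e^t\}$, and let $\chi\in C_c^\infty(D)$. The matrix $R$ is constant on $D$. We transport $\mathbf 1_A(e)\chi(z)$ along the characteristics, and obtain
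\[
\phi(e',y',w')=\mathbf 1_A(e)\,\chi\big(R^{\sf T}(y'+d_e-tw'),\ R^{\sf T}w'\big).
\]
We set $\phi=0$ when $e'$ is not the image of a point of $A$. This function is bounded and measurable. It is smooth in $w'$, with bounded gradient, and is supported in $\Phi(A\times D)$. Moreover
\[
(\nabla_{w'}\phi)\circ\Phi=\mathbf 1_A\,R\,(\nabla_w\chi-t\nabla_y\chi).
\]
Apply \eqref{ibp} to $\phi$ and use (a). This gives
\[
\E_\nu\big[\mathbf 1_A(\nabla_w\chi-t\nabla_y\chi)\big]=-\E_\nu\big[\mathbf 1_A\,\chi\,R^{\sf T}(\xi_B\circ\Phi)\big].
\]
Subtracting this from \eqref{ibp} for $\mathbf 1_A\chi$, we get
\[
\E_\nu[\mathbf 1_A\nabla_y\chi]=-\E_\nu[\mathbf 1_A\,\chi\,\zeta^{B,t}],\qquad
\zeta^{B,t}:=\frac{\xi_B-R^{\sf T}(\xi_B\circ\Phi)}t\in L^2(O^t,\nu).
\]
Since $A$ is arbitrary, and countably many $D$ and $\chi$ suffice, $\nabla_y\nu_e=\zeta^{B,t}\nu_e$ on $O_e^t$ for almost every $e$.

The left-hand side does not depend on $t$. Hence the functions $\zeta^{B,t}$ agree almost everywhere on the overlaps of their domains. By (c) they define one function $\zeta^B$, the logarithmic derivative of $\nu_e$ on all of $\Delta_e\times\R^B$. By (a) and (b), it satisfies \eqref{cov} for $s=0$. As $\zeta^B$ depends only on $\nu$, the same holds for every rational $s$.

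For small $t$ no particle of $B$ collides, so $R$ is the identity and
\[
\zeta^B_j(\omega(0))=\frac{\xi_j(\omega(0))-\xi_j(\omega(t))}t .
\]
Thus $\zeta_j^B$ does not depend on the block containing $j$. Its covariance under $\sigma$ follows from the invariance of $\nu$.
\end{proof}

\subsection{Long time limit}

\begin{prop}\label{propunif}
We have $\zeta_j=0$ almost surely. Consequently, for every block and almost every $e$, the vector $y$ is uniform on $\Delta_e$ and independent of $w$ under $\nu_e$.
\end{prop}

\begin{proof}
By the ergodic theorem, almost surely and for every $t\in\Q$, the limits
\[
\mathcal I(t)=\lim\frac1{|B|}\sum_{j\in B}\xi_j(\omega(t))^2,\qquad
\mathcal J(t)=\lim\frac1{|B|}\sum_{j\in B}\zeta_j(\omega(t))^2
\]
exist as $k\to-\infty$ and $l\to+\infty$. A priori $\mathcal J(t)$ may be infinite. We have
\[
\E\,\mathcal I(t)=\bar I:=\frac1p\sum_{j=1}^pI_j(\nu),\qquad \E\,\mathcal J(t)=\frac1p\sum_{j=1}^p\E_\nu\zeta_j^2 .
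\]
Fix a realisation for which these limits exist and for which \eqref{cov} holds for all blocks and all rational times.

Let $t_0$ be any real number. By Lemma \ref{lemcuts}, there are a neighbourhood of $t_0$ and blocks $B$ increasing to $\Z$ that are isolated throughout this neighbourhood. For rational $s<t$ in it, \eqref{cov} and the orthogonality of $R$ give
\[
\frac1{|B|}\sum_{j\in B}\xi_j(\omega(t))^2=\frac1{|B|}\sum_{j\in B}\big(\xi_j(\omega(s))-(t-s)\zeta_j(\omega(s))\big)^2 .
\]
The right-hand sides are polynomials in $t$ of degree at most two. They converge at infinitely many points, so their coefficients converge. Hence, near $t_0$, the function $\mathcal I$ agrees on $\Q$ with a polynomial of degree at most two, whose coefficient of $t^2$ is $\mathcal J(s)$.

Since $\R$ is connected, one polynomial works on all of $\Q$, and its coefficient of $t^2$ is $\mathcal J(0)$. Therefore
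\[
2t^2\mathcal J(0)=\mathcal I(t)+\mathcal I(-t)-2\mathcal I(0)\le\mathcal I(t)+\mathcal I(-t).
\]
Taking expectations, $\E\,\mathcal J(0)\le\bar I/t^2$. Letting $t\to\infty$ proves that $\zeta_j=0$. Thus $\nabla_y\nu_e=0$ on $\Delta_e\times\R^B$, and the last assertion follows because $\Delta_e$ is connected.
\end{proof}

\subsection{Identification of the stationary states}

\begin{prop}\label{proprefl}
For each $j$, the measure $\nu$ is invariant under the map that applies $R_j$ to the velocities and leaves the gaps unchanged.
\end{prop}

\begin{proof}
Take $B=\{j,j+1\}$. By Proposition \ref{propunif}, we can write
\[
\nu=\Lambda(de,dw)\,\mathbf 1_{\Delta_e}(y)\,dy
\]
for a $\sigma$-finite measure $\Lambda$. We must show that $\Lambda$ is invariant under $R_j$.

Fix $M,\varepsilon>0$, and a rational $t>0$ with $tM<\frac\varepsilon4\min_i\sqrt{m_i}$. If $|w|\le M$, the two particles of $B$ then move by less than $\varepsilon/4$ during $[0,t]$. Let $A\subset E_t$ be a Borel set on which $q_l-q_k>4\varepsilon$ initially, and on which particles $k$ and $l$ move by less than $\varepsilon/4$. Set
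\[
Y(w)=\big\{y:\ \varepsilon<q_j-q_k<2\varepsilon,\quad 0<r_j<t|v_j-v_{j+1}|\big\}.
\]
A collision reverses the relative velocity, so $Y(R_jw)=Y(w)$. For a Borel set $W\subset\{|w|\le M,\ v_j>v_{j+1}\}$, consider
\[
P_1=\{e\in A,\ w\in W,\ y\in Y(w)\},\qquad P_2=\{e\in A,\ w\in R_jW,\ y\in Y(w)\}.
\]
Both sets lie in $O^t$. On $P_1$ the pair collides exactly once, and on $P_2$ it does not collide.

Let $A'$ be the image of $A$ under $e\mapsto e'$. By \eqref{Phi}, both $\Phi(P_1)$ and $\Phi(P_2)$ lie over $A'\times R_jW$, and their fibres over $(e',w')$ have the same area $|Y(w')|$. They thus have the same $\nu$-measure. By (a), $\nu(P_1)=\nu(P_2)$, that is,
\[
\int_{A\times W}|Y(w)|\,d\Lambda=\int_{A\times R_jW}|Y(w)|\,d\Lambda .
\]
The weight $|Y|$ is invariant under $R_j$, and is positive off the fixed line of $R_j$. Hence $\Lambda$ is invariant on $A\times\{|w|\le M\}$. By (c), for each $M$, countably many such sets $A$ cover almost every $e$. This proves the proposition.
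\end{proof}

\begin{lemma}\label{lemgroup}
For a block $B$, let $V_B\subset\R^B$ be the orthogonal complement of $(\sqrt{m_j})_{j\in B}$. If $B$ is long enough, the reflections $R_j$ with $j,j+1\in B$ generate a dense subgroup of the orthogonal group $O(V_B)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmstat}]
Let $B_n=\{-n,\dots,n\}$. Let $\mathcal F_n$ be generated by the $(r_j,w_j)$ with $j\notin B_n$, and by the three sums
\[
\sum_{B_n}r_j,\qquad \sum_{B_n}\sqrt{m_j}\,w_j,\qquad \sum_{B_n}w_j^2 .
\]
These $\sigma$-fields decrease. Given $\mathcal F_n$, the gaps $(r_j)_{j\in B_n}$ are uniform on their simplex and independent of the velocities, by Proposition \ref{propunif}. The maps preserving $\nu$ form a closed subgroup of $O(V_{B_n})$. So for large $n$, Proposition \ref{proprefl} and Lemma \ref{lemgroup} show that $(w_j)_{j\in B_n}$ is uniform on the sphere of given momentum and energy.

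By the ergodic theorem, the three sums divided by $|B_n|$ converge almost surely. We denote the limits by $\lambda$, $U$ and $U^2+\Theta$. The finite-dimensional marginals of uniform measures on large simplices and spheres converge to products of exponential and Gaussian laws, see \cite{DF}. By reverse martingale convergence, the law of $\omega$ given $\bigcap_n\mathcal F_n$ is therefore $\G_{\lambda,U,\Theta}$. Absolute continuity of the marginals of $\nu$ excludes $\lambda=0$ and $\Theta=0$.
\end{proof}

\section{Local equilibrium}\label{secloc}

We prove Theorem \ref{thmloc} by showing that the local limit satisfies the assumptions of Theorem \ref{thmstat}.

\paragraph{Step 1: compactness.}
For $s\in\R$ set
\[
q_j^N(s)=q_{J+j}(N\tau+s)-q_J(N\tau),\qquad w_j^N(s)=w_{J+j}(N\tau+s).
\]
Times outside $[0,NT]$ occur with vanishing probability, and we freeze the process there. We have $\E\,r_j^N(0)\le p$ and $\E\,w_j^N(s)^2\le C$. The paths $q_j^N$ are therefore tight in $C(\R)$, and the variables $w_j^N(s)$, $s\in\Q$, are tight. We pass to a subsequence along which all of them converge in law, jointly with $(\tau,X^N)$.

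The limit paths satisfy $\E\int_I\dot q_j^2<\infty$ on compact intervals. The sequence $(r_j(0),q_j(\cdot)-q_j(0))_j$ is stationary under the shift by $p$. Changing $\tau$ by $s/N$ changes its law by $O(1/N)$ in total variation. Hence the limit configurations $\omega(s)$, $s\in\Q$, have a common $\sigma$-invariant law $\nu$, and $\E_\nu[r_j+w_j^2]<\infty$.

Under $\pi_N$, the variables $(r_j,w_j)_{1\le j<N}$ have density at most $e^N$ with respect to the corresponding marginal of $\G_{1,0,1}$. By \eqref{bounds}, their relative entropy with respect to that marginal is at most $CN$ under $f_t$. Shearer's inequality, convexity and lower semicontinuity show that the marginal of $\nu$ on any window of $k$ labels has relative entropy at most $Ck$. It is thus absolutely continuous, and in particular the gaps are almost surely positive.

\paragraph{Step 2: the limit is tame.}
Let $I$ be a compact interval containing $0$. The first condition of tameness follows from the ergodic theorem.

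For the second, put $D_j=\sup_{t\in I}|q_j(t)-q_j(0)|$. This is a stationary integrable sequence, so $D_n/n\to0$ as $n\to\pm\infty$. The displacements telescope in a sum of consecutive gaps. Hence, for every $t\in I$, the averages of the $r_j(t)$ converge in both directions to the same limit $\lambda>0$ as at time $0$.

Moreover $r_j(t)\le L_j:=r_j(0)+D_j+D_{j+1}$. By the ergodic theorem there is a random $M<\infty$ such that the limiting average of $L_j\mathbf 1_{\{L_j>M\}}$ is at most $\lambda/4$. It follows that the labels with $r_j(t)\ge\lambda/2$ have lower density at least $\lambda/(4M)$, for every $t\in I$.

\paragraph{Step 3: the limit is a regular motion.}
We have $|S(w)-w|\le\min(|w|,\gamma|w|^3)\le\sqrt\gamma\,w^2$. The total size of the kicks received by particle $J+j$ in a bounded time interval therefore has mean $O(\sqrt\gamma)$. By Skorokhod's theorem, we may assume that these total sizes tend to zero and that the convergences of Step 1 hold almost surely.

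Fix a block and rational times $s<s'$. Suppose that its two boundary gaps stay positive on $[s,s']$ in the limit. Then they do so for large $N$, and the block evolves by its own collisions and kicks. The limit state of the block at time $s$ has an absolutely continuous law. Almost surely, its billiard motion is generic and has no collision at a rational time. By the stability recalled in Section \ref{prelim}, the limit paths and the limit velocities at rational times are those of this billiard motion.

By Step 2 and Lemma \ref{lemcuts}, every time has a neighbourhood with rational endpoints in which each particle belongs to such a block. The limit is therefore a regular motion, and $\nu$ is a stationary state.

\paragraph{Step 4: Fisher information.}
Let $\phi$ be a $C_c^1$ function of finitely many coordinates. The function $2\pa_{w_j}\phi-\phi^2$ is bounded and uniformly continuous. One additional kick on particle $J+j$ changes its mean by $o(1)$. Hence, by \eqref{bounds},
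\[
\E_\nu\big[2\pa_{w_j}\phi-\phi^2\big]\le\limsup_N\E\,I_{J+j}(K_{J+j}f^{\rm c}_\tau)\le C .
\]
So $I_j(\nu)<\infty$, and Theorem \ref{thmstat} applies.

\paragraph{Step 5: conditioning on the macroscopic point.}
Replacing $J$ by $J+p$ changes $X^N$ by a quantity that tends to zero in probability. The law of $(\tau,X,\omega)$ is thus invariant under $\omega\mapsto\sigma\omega$. Let $\chi$ be a bounded function of $(\tau,X,\lambda,U,\Theta)$, and let $\phi$ be a bounded local function of $\omega$. The parameters are shift invariant and each Gibbs state is ergodic, so
\[
\E[\chi\,\phi(\omega)]=\lim_{n\to\infty}\E\Big[\chi\,\frac1n\sum_{i=1}^n\phi(\sigma^i\omega)\Big]=\E\Big[\chi\int\phi\,d\G_{\lambda,U,\Theta}\Big].
\]
This completes the proof of Theorem \ref{thmloc}.\qed

\section{Macroscopic limit}\label{seceuler}

We now apply the relative entropy method of \cite{Yau}. Since $f_0=\psi_0$, we have $H(f_0|\pi_N)\le CN$ and $\E\,\mathcal E(0)^3\le CN^3$. The previous results therefore apply. Put
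\[
\mathcal H_N(t)=\frac1N\E\,H(f_t^{\rm c}|\psi_t).
\]
Then $\mathcal H_N(0)=0$, and $H(f_t|\psi_t)\le N\mathcal H_N(t)$ by convexity.

\subsection{Evolution of the relative entropy}

Write $\beta=1/\theta$ and $c=v-u$. For a particle of mass $m$, with $w=\sqrt m\,v$, define
\[
g(t,x,w)=\tfrac12\beta mc^2+\tfrac12\log\theta-\log n .
\]
Up to a constant independent of $t$, the quantity $N\mathcal H_N(t)$ equals $-\bar h(t)+\E\sum_jg(t,q_j/N,w_j)$. Two colliding particles are at the same point and conserve momentum and energy. The sum is therefore unchanged by collisions.

We use \eqref{prod}, and bound $I_j$ from below with the test function $\phi=\beta(w_j-\sqrt{m_j}\,u)$ and \eqref{ibp}. This gives, for $s\le t$,
\begin{equation}\label{relent}
\mathcal H_N(t)-\mathcal H_N(s)\le\int_s^t\frac1N\sum_{j=1}^N\E\,Y_j^N\Big(t',\frac{q_j(Nt')}N,w_j(Nt')\Big)dt' .
\end{equation}
Here, with $m=m_j$,
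\begin{align*}
Y_j^N={}&(\pa_t+v\pa_x)g+\kappa_N\Big[3w^2-\beta+\beta^2\big((S(w)-\sqrt m\,u)^2+2\gamma\big)\Big]\\
&+\frac{N\beta}2\Big[(S(w)-\sqrt m\,u)^2-(w-\sqrt m\,u)^2\Big].
\end{align*}

\begin{lemma}\label{lemY}
We have $Y_j^N\le C+Cw^6/N^3$. The functions $Y_j^N$ converge locally uniformly to continuous functions $Y_j$ that are bounded above. Let $\widehat Y(t,x,U,\Theta)$ be the average over $1\le j\le p$ of the mean of $Y_j(t,x,w)$ for $w\sim\mathcal N(\sqrt{m_j}\,U,\Theta)$. Then
\begin{equation}\label{Yhat}
\widehat Y\le C\big[\beta(U-u)^2+\beta\Theta-1-\log(\beta\Theta)\big].
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
N\big(S(w)^2-w^2\big)=-\frac{2\kappa_Nw^4}{1+2\gamma w^2},\qquad N|S(w)-w|\le\kappa_N|w|^3 .
\]
Hence $Y_j^N\le C(1+|w|^3)-c_0\min(w^4,Nw^2)$ for some $c_0>0$. For a small constant $c_1>0$, this is bounded above uniformly on $|w|\le c_1N$. For $|w|>c_1N$ we use $|w|^3\le w^6/(c_1N)^3$. This proves the first bound.

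Since $N(S(w)-w)\to-\kappa w^3$, the limit is
\[
Y_j=(\pa_t+v\pa_x)g+\kappa\big[3w^2+\beta(\beta mc^2-1)-\beta\sqrt m\,c\,w^3\big].
\]
It is a polynomial in $w$ with leading term $-\kappa\beta w^4$, so it is bounded above.

Let $D=\pa_t+u\pa_x$. Equations \eqref{euler} give
\[
D\beta=2\beta\pa_xu-\kappa\beta^2G,\qquad D\big(\tfrac12\log\theta-\log n\big)=\tfrac12\kappa\beta G .
\]
Using also the equation for $Du$, we find
\begin{align*}
(\pa_t+v\pa_x)g={}&\frac{\pa_x\beta}2\,(mc^3-3\theta c)+\frac{\beta\,\pa_x(n\theta)}n\,(m-1)c\\
&-\kappa\beta\Big[mcF+\frac G2(\beta mc^2-1)\Big],
\end{align*}
where $F$ and $G$ are evaluated at $(u,\theta)$.

Put $a=U-u$ and $b=\Theta-\theta$. Denote by $\langle\cdot\rangle$ the average that defines $\widehat Y$. Then
\begin{gather*}
\langle c\rangle=\langle mc\rangle=a,\qquad \langle mc^2\rangle=a^2+\Theta,\qquad \langle mc^3\rangle=a^3+3a\Theta,\\
\langle w^2\rangle=U^2+\Theta,\qquad \langle\sqrt m\,c\,w^3\rangle=-aF(U,\Theta)+3\Theta(U^2+\Theta).
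\end{gather*}
Since $1-G/2=3\theta(u^2+\theta)$, we obtain
\begin{align*}
\widehat Y={}&\frac{\pa_x\beta}2(a^3+3ab)+\kappa\beta\,a\big[F(U,\Theta)-F(u,\theta)\big]\\
&-3\kappa\beta\,b\,(U^2+\Theta-u^2-\theta)+3\kappa\beta\,a^2(u^2+\theta).
\end{align*}
This vanishes to second order at $a=b=0$, uniformly in $(t,x)$. It is also bounded above, because each $Y_j$ is. Therefore $\widehat Y\le C\min(1,a^2+b^2)$, which implies \eqref{Yhat}.
\end{proof}

\subsection{Proof of Theorem \ref{thmeuler}}

By Proposition \ref{propapriori},
\[
N^{-4}\,\E\sum_jw_j^6\le8N^{-4}\,\E\,\mathcal E^3\le C/N .
\]
With \eqref{relent} and Lemma \ref{lemY}, this gives
\begin{equation}\label{oneside}
\mathcal H_N(t)-\mathcal H_N(s)\le C(t-s),\qquad s\le t .
\end{equation}
In particular $\mathcal H(t)=\limsup_N\mathcal H_N(t)$ is bounded.

Fix $t>0$. Choose a subsequence along which $\mathcal H_N(t)\to\mathcal H(t)$, and along which $(\tau,X^N,\omega^N)$ converges, with $\tau$ now uniform in $[0,t]$. The functions $Y_j^N-Cw^6/N^3$ are uniformly bounded above and converge locally uniformly. So \eqref{relent}, the reverse Fatou lemma and Theorem \ref{thmloc} give
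\[
\mathcal H(t)\le\frac tp\sum_{j=1}^p\E\,Y_j(\tau,X,w_j)=t\,\E\,\widehat Y(\tau,X,U,\Theta).
\]
By \eqref{Yhat},
\begin{equation}\label{up}
\mathcal H(t)\le Ct\,\E\big[\beta(U-u)^2+\beta\Theta-1-\log(\beta\Theta)\big],
\end{equation}
where $u$ and $\beta$ are evaluated at $(\tau,X)$.

We now bound the right-hand side by the relative entropy at earlier times. Under $\psi_s$, the variables
\[
z_j=\sqrt{\beta(s,q_j/N)}\,\big(w_j-\sqrt{m_j}\,u(s,q_j/N)\big)
\]
are independent standard Gaussians. Let $k$ be a multiple of $p$. By Shearer's inequality and convexity, the law of $(z_{J+1},\dots,z_{J+k})$ at time $N\tau$ has relative entropy at most $\frac kt\int_0^t\mathcal H_N(s)\,ds$ with respect to the standard Gaussian law. By lower semicontinuity and the reverse Fatou lemma, the limit sequence $(z_j)_{j\in\Z}$ has specific relative entropy at most $\frac1t\int_0^t\mathcal H(s)\,ds$.

By Theorem \ref{thmloc}, this limit sequence is a mixture of products of the laws $\mathcal N(\sqrt{\beta m_j}\,(U-u),\beta\Theta)$. The specific relative entropy of a shift invariant measure, with respect to a product measure, is the average of those of its ergodic components \cite[Chapter 15]{Georgii}. Thus
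\[
\frac12\,\E\big[\beta(U-u)^2+\beta\Theta-1-\log(\beta\Theta)\big]\le\frac1t\int_0^t\mathcal H(s)\,ds .
\]
Together with \eqref{up}, this gives $\mathcal H(t)\le C\int_0^t\mathcal H(s)\,ds$. By Gronwall's lemma, $\mathcal H=0$. By \eqref{oneside}, the convergence $\mathcal H_N\to0$ is uniform on $[0,T]$.

It remains to deduce \eqref{lln}. Under $\psi_t$ the positions are an ordered independent sample. The $p$ residue classes of labels interlace, so each carries a fraction $1/p$ of the empirical measure, up to an error that vanishes uniformly when tested against a given continuous function. Given the positions, the velocities are independent Gaussians. By Bernstein's inequality, the event $A$ that the two sides of \eqref{lln} differ by more than $\delta$ satisfies $\psi_t(A)\le Ce^{-c_\delta N}$, uniformly in $t$. The entropy inequality
\[
f_t(A)\le\frac{H(f_t|\psi_t)+\log2}{\log(1+1/\psi_t(A))}
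\]
concludes the proof.\qed

\subsection{Proof of Corollary \ref{corzero}}

System \eqref{euler} is symmetrisable hyperbolic for $n,\theta>0$, and its source term is smooth. We use the standard energy estimates and continuation principle for such systems \cite[Chapter 2]{Majda}. They give $\kappa_0>0$ such that, for $\kappa\le\kappa_0$, the solution with the given initial data is smooth on $[0,T]$ and lies within $C\kappa$ of the Euler solution in the uniform norm.

Let $(\varphi_i)$ be dense in the unit ball of $C(\T)$. Let $\Xi_i^{N,\kappa}(t)$ be the difference of the two sides of \eqref{lln} for $\varphi_i$, when the gas has $\kappa_N=\kappa$ and the right-hand side is the Euler solution. Set
\[
d_N(\kappa)=\sup_{t\le T}\sum_i2^{-i}\,\E\min\big(1,|\Xi_i^{N,\kappa}(t)|\big).
\]
Theorem \ref{thmeuler} shows that $\limsup_Nd_N(\kappa_N)\le C\kappa$ whenever $\kappa_N\to\kappa\in(0,\kappa_0]$, with $C$ independent of $\kappa$. By compactness, for each integer $k>1/\kappa_0$,
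\[
\limsup_N\ \sup_{1/k\le\kappa\le\kappa_0}\big(d_N(\kappa)-C\kappa\big)\le0 .
\]
We can therefore choose $k_N\to\infty$ so that, for large $N$, the supremum with $k=k_N$ is at most $1/k_N$. Put $\kappa_N^*=1/k_N$. If $\kappa_N^*\le\kappa_N\to0$, then $d_N(\kappa_N)\to0$. The bound $\E\,\mathcal E\le CN$ is uniform for $\kappa_N\le\kappa_0$, so the convergence extends from the $\varphi_i$ to all continuous test functions.\qed

\appendix
\section{The group generated by the collisions}

\begin{proof}[Proof of Lemma \ref{lemgroup}]
We use the theorem of Eaton and Perlman \cite{EP}: if the closed subgroup of an orthogonal group generated by a family of reflections is infinite and acts irreducibly, then it is the whole orthogonal group.

The vectors $\alpha_j$ with $j,j+1\in B$ form a basis of $V_B$. Put $a_j=m_{j+1}/(m_j+m_{j+1})$. The angle $\vartheta_j$ between $\alpha_j$ and $\alpha_{j+1}$ satisfies
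\[
\cos^2\vartheta_j=\frac{m_{j+1}^{-2}}{(m_j^{-1}+m_{j+1}^{-1})(m_{j+1}^{-1}+m_{j+2}^{-1})}=(1-a_j)\,a_{j+1}>0 .
\]
A subspace invariant under $R_j$ either contains $\alpha_j$ or is orthogonal to it. Since consecutive vectors $\alpha_j$ are not orthogonal, an invariant subspace contains all of them or is orthogonal to all of them. The action on $V_B$ is thus irreducible.

The masses are not all equal, so some $a_j$ differs from $1/2$. By periodicity,
\[
\prod_{j=1}^p\cos^2\vartheta_j=\prod_{j=1}^pa_j(1-a_j)<4^{-p}.
\]
Every long enough block therefore contains three consecutive particles with $0<\cos^2\vartheta_j<1/4$.

A finite irreducible reflection group of rank at least $9$ is of type $A$, $B$ or $D$ \cite[Chapter 2]{Humphreys}. In these groups, the squared cosine of the angle between two distinct mirrors is $0$, $1/4$ or $1/2$. Our group is therefore infinite when $B$ is long enough, and the lemma follows.
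\end{proof}

\end{document}
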